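\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

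\title[Quantitative chaos for Vlasov--Maxwell]{Quantitative Propagation of Chaos for the Vlasov--Maxwell System down to the Classical Electron Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ relativistic rigid charges of radius $r$, coupled to the Maxwell field in mean field scaling, with independent Brownian noises acting on their momenta. Retardation, radiation and self-interaction are all retained.
We derive the three-dimensional Vlasov--Maxwell system, with a rate and for as long as its solution is regular, for $r=N^{-c}$ with any $c\in(0,1)$ and a noise that vanishes as a power of $N$. Fixed noise gives the Vlasov--Maxwell--Fokker--Planck system. For convergence of the fields in energy norm, the range $c<1$ is optimal.
Without noise we reach $c<1/3$; the best exponent previously known to us is $1/12$.
The proof combines Sznitman's coupling with a sewing estimate for the self-force, a partial change of measure and the energy balance.\\[1ex]
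\textbf{MSC2020 Subject Classification:} 82C22, 35Q83, 35Q61, 60H10, 60H50.
\end{abstract}

\maketitle

\section{Introduction}

Consider $N\ge2$ identical charges in $\RR^3$, with positions $X^i$ and momenta $P^i$. Each carries the rigid charge profile $\chi_r=r^{-3}\chi(\cdot/r)$, where $r\in(0,1]$ and $\chi$ is a smooth radial probability density supported in $\{|x|\le1/2\}$. Set $\gamma(p)=\sqrt{1+|p|^2}$ and $v(p)=p/\gamma(p)$, and denote by
\[
\cL(p)F:=E+v(p)\times B
\]
the Lorentz force of a field $F=(E,B)$. The particles $Z^i=(X^i,P^i)$ and the field $F^N=(E^N,B^N)$ evolve by
\begin{equation}\label{eq:IPS}
\begin{gathered}
\dd X^i_t=v(P^i_t)\dd t,\qquad \dd P^i_t=\cL(P^i_t)(\chi_r*F^N_t)(X^i_t)\dd t+\sigma\dd W^i_t,\\
\partial_tE^N=\curl B^N-\frac1N\sum_{i=1}^Nv(P^i)\chi_r(\cdot-X^i),\qquad \partial_tB^N=-\curl E^N,
\end{gathered}
\end{equation}
with $\dv E^N=\frac1N\sum_i\chi_r(\cdot-X^i)$ and $\dv B^N=0$. The $W^i$ are independent Brownian motions and $\sigma\in[0,1]$. For $\sigma=0$ this is the Abraham model of classical electrodynamics \cite{Spo04}. Each particle feels the whole field, including the part which it has generated itself.

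When $N\to\infty$, $r\to0$ and $\sigma\to\bar\sigma$, the \emph{empirical measure} $\mu^N_t:=\frac1N\sum_i\delta_{Z^i_t}$ and the field $F^N$ are expected to approach a solution $(f,F)$ of
\begin{equation}\label{eq:VM}
\begin{gathered}
\partial_tf+v(p)\cdot\nabla_xf+\cL(p)F\cdot\nabla_pf=\tfrac{\bar\sigma^2}2\Delta_pf,\\
\partial_tE=\curl B-j,\quad\partial_tB=-\curl E,\quad\dv E=\rho,\quad\dv B=0,
\end{gathered}
\end{equation}
where $\rho=\int f\dd p$ and $j=\int vf\dd p$. This is the \emph{relativistic Vlasov--Maxwell system} if $\bar\sigma=0$, and its Fokker--Planck version otherwise. The associated non-linear processes $\bar Z^i=(\bar X^i,\bar P^i)$ solve
\begin{equation}\label{eq:MKV}
\dd\bar X^i_t=v(\bar P^i_t)\dd t,\qquad\dd\bar P^i_t=\cL(\bar P^i_t)F_t(\bar X^i_t)\dd t+\bar\sigma\dd W^i_t,\qquad\bar Z^i_0=Z^i_0.
\end{equation}

How much such a derivation says depends on how small $r$ may be, and there are two lengths to compare it with. One is the distance $N^{-1/3}$ between neighbouring particles. The other is the \emph{classical electron radius} $N^{-1}$, at which the electrostatic self-energy $N^{-2}r^{-1}$ of a particle reaches its rest mass $N^{-1}$.
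To our knowledge, the strongest available result is Lazarovici's \cite{Laz16}, for $\sigma=0$ and $r\ge N^{-c}$ with $c<1/12$. In that regime a typical charge overlaps with more than $N^{3/4}$ others. Deriving \eqref{eq:VM} from charges which are small compared with their spacing has remained open, with or without noise.
We solve this problem in the presence of a noise which may vanish in the limit, and we do so at all power scales above the classical electron radius.

\begin{ass}\label{ass:main}
Let $T\in(0,\infty)$ and $\bar\sigma\in[0,1]$, and let $f_0$ be a Lipschitz, compactly supported probability density on $\RR^6$. The pair $(f,F)$ solves \eqref{eq:VM} on $[0,T]$, where $F\in C([0,T];H^1(\RR^3))$ is bounded and Lipschitz in $(t,x)$, and $f_t$ is the law of the solution to \eqref{eq:MKV} with initial law $f_0$.
\end{ass}

We take the $Z^i_0$ i.i.d.\ with law $f_0$ and independent of the noises. The initial field must satisfy Gauss's law, so we attach to each particle its comoving Coulomb field. For a unit point charge of momentum $p$ this is
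\[
S_p:=(S^{\rm el}_p,\,v(p)\times S^{\rm el}_p),\qquad S^{\rm el}_p(y):=\frac{\gamma(p)\,y}{4\pi(|y|^2+(p\cdot y)^2)^{3/2}}.
\]
With $F^{\rm in}:=F_0-\iint S_p(\cdot-x)f_0(x,p)\dd x\dd p$, which is divergence free, we set
\begin{equation}\label{eq:data}
F^N_0:=\chi_r*\Big(F^{\rm in}+\frac1N\sum_{i=1}^NS_{P^i_0}(\cdot-X^i_0)\Big).
\end{equation}

\begin{thm}\label{thm:main}
Let Assumption~\ref{ass:main} hold and let $\eta\in(0,1)$. The following statements are true, with constants independent of $N$, $r$ and $\sigma$.
\begin{enumerate}[label=\roman*)]
\item System \eqref{eq:IPS} with data \eqref{eq:data} has a unique strong solution on $[0,T]$.
\item For all $N\ge2$ and $r,\sigma\in(0,1]$,
\begin{equation}\label{eq:main}
\sup_{t\le T}\EE\|F^N_t-F_t\|^2_{L^2}+\EE\Big[1\wedge\sup_{t\le T}|Z^1_t-\bar Z^1_t|^2\Big]\le CN^\eta\err,
\end{equation}
where
\[
\err:=r^2+|\sigma-\bar\sigma|^2+\frac1{\sigma^2Nr}.
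\]
\item For the same parameters and every $\phi\in W^{1,\infty}(\RR^6)$,
\[
\sup_{t\le T}\EE|\langle\phi,\mu^N_t-f_t\rangle|^2\le C\|\phi\|^2_{W^{1,\infty}}N^\eta\err.
\]
\item Let $\sigma=\bar\sigma=0$, let $D_x^2F$ be bounded and let $m\ge1$. There is $r_0>0$ such that, if $N^{-1/3+\eta}\le r\le r_0$, then with probability at least $1-N^{-m}$
\[
\sup_{t\le T}\Big(\|\chi_r*F^N_t-F_t\|_{L^\infty}+\max_{i\le N}|Z^i_t-\bar Z^i_t|\Big)\le Ce^{C\sqrt{\log(1/r)}}\Big(r^2+\sqrt{\frac{\log N}{Nr}}\Big).
\]
\end{enumerate}
\end{thm}

\begin{rem}[Optimality]\label{rem:sharp}
Let $F_0^N\in L^2$ be any field obeying Gauss's law. The gradient part of $E^N_0-E_0$ in the Helmholtz decomposition is $\frac1N\sum_i\chi_r*S^{\rm el}_0(\cdot-X_0^i)-S^{\rm el}_0*\rho_0$. Computing its variance gives
\[
\EE\|F^N_0-F_0\|^2_{L^2}\ge\frac{\|\chi*S_0\|_{L^2}^2}{Nr}-\frac{\|S_0*\rho_0\|^2_{L^2}}N.
\]
Hence the left side of \eqref{eq:main} can tend to zero only if $Nr\to\infty$. Moreover, for fixed $\sigma=\bar\sigma>0$ and $r\le N^{-1/3}$, estimate \eqref{eq:main} is sharp up to the factor $N^\eta$. We make no optimality claim about its dependence on $\sigma$.
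\end{rem}

\begin{rem}
The particles are exchangeable and the $\bar Z^i$ are independent. So if $N^\eta\err\to0$, then for each fixed $k$ the law of $(Z^1,\dots,Z^k)$ on path space converges weakly to the $k$-fold product of the law of $\bar Z^1$.
\end{rem}

\begin{ex}[Vanishing Noise]
Let $\bar\sigma=0$, $r=N^{-c}$ and $\sigma=N^{-s}$. Theorem~\ref{thm:main} yields the collisionless Vlasov--Maxwell system, at a polynomial rate, whenever
\[
0<c<1,\qquad 0<s<\frac{1-c}2.
\]
No solution of a Fokker--Planck equation is needed for this. If $f_0\in C_c^\infty$ and $F_0\in H^\infty$ satisfy the constraints, then Assumption~\ref{ass:main} holds for some $T>0$ \cite{Wol84}, and the solution stays regular as long as its momentum support is bounded \cite{GS86}.
\end{ex}

\begin{ex}[Fixed Noise]
Let $\sigma=\bar\sigma>0$ and $r=N^{-c}$ with $c\in[1/3,1)$. The limit is the Vlasov--Maxwell--Fokker--Planck system, and $\sup_t\EE\|F^N_t-F_t\|_{L^2}^2=N^{c-1+o(1)}$.
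\end{ex}

\subsection{Main Ideas of the Proof}\label{sec:ideas}

Following Sznitman \cite{Szn91}, subtract \eqref{eq:MKV} from \eqref{eq:IPS}. Apart from a Lipschitz term and $(\sigma-\bar\sigma)W^1_t$, the difference $P^1_t-\bar P^1_t$ consists of
\[
R^1_t=\int_0^t\cL(P^1_s)(\chi_r*F^{\rm oth}_s-F_s)(X^1_s)\dd s,\qquad R^2_t=\int_0^t\cL(P^1_s)(\chi_r*F^{\rm own}_s)(X^1_s)\dd s,
\]
where $F^{\rm own}$ is the field of particle $1$ and $F^{\rm oth}=F^N-F^{\rm own}$. For small $r$, neither integrand has a useful pointwise bound. The energy controls the field only in $L^2$. The self-force depends on the past of the particle, and along a Brownian momentum its natural size is $\sigma N^{-1}r^{-3/2}$, which for fixed $\sigma$ diverges when $r\ll N^{-2/3}$.

Galeati, L\^e and Mayorcas \cite{GLM24} met an obstacle of this kind for first order systems with distributional kernels, and our treatment of the self-force draws on their way around it. They keep the coupling, but estimate only \emph{time integrals} of the singular drift along noise-driven paths, by sewing, uniformly in $N$ and in the regularization. Their comparison is also \emph{asymmetric}: only one of the two processes has to be well behaved. Their theorem does not apply here, since for second order systems it is expected to require $C^{2/3+}$ kernels, and since our forces have memory. Our proof has four steps.

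\begin{enumerate}[label=\roman*)]
\item We replace the self-force, up to an error which is small in $L^2(0,T)$, by a function $\Theta(t,P_t)$ of the present momentum and the past noise. This function is large, but its time integral is small and smooth in $p$. By sewing, $\Theta$ hardly moves the particle and hardly compresses phase space.
\item We compare a test charge in an arbitrary field with the characteristic \eqref{eq:MKV} driven by the same noise. Only $F$ has to be Lipschitz, and the error involves only the $L^2$-distance of the two fields.
\item A Girsanov transform removes the action of particle $1$ on the others and turns it into a test charge. Its cost is about $(\sigma^2Nr)^{-1}$. It yields a conditional density bound, whose role resembles that of the local nondeterminism used in \cite{GLM24}.
\item The energy balance for $F^N-F$ closes the estimate. After the comparison has failed for a particle, we have no control on its motion. The energy it can still radiate, however, is limited by its kinetic energy at that moment and by what the noise supplies.
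\end{enumerate}

Several of these tools are borrowed. Integrals of the type in step i) are the non-linear Young integrals of Catellier and Gubinelli \cite{CG16}. Partial Girsanov transforms are due to Jabir, Talay and Toma\v{s}evi\'c \cite{JTT18,Tom23}; unlike them, we keep the force that the other particles exert on the tagged one. The functional in step iv) is a modulated energy in the sense of \cite{Bre00,Ser20}. The proof of Theorem~\ref{thm:main}~iv) adapts the argument of Lazarovici and Pickl \cite{LP17}, including their second order Gr\"onwall estimate, to retarded fields.

\subsection{Context and Earlier Work}

The dynamics of Abraham charges is developed in \cite{KS00,Spo04}, and the problem of basing \eqref{eq:VM} on a particle model is discussed in \cite{EK20}. For a fixed form factor, mean field limits were proved by Elskens, Kiessling and Ricci \cite{EKR09} for a scalar wave field, and by Golse \cite{Gol12} for the Maxwell field. The limit is then a regularized equation. Lazarovici \cite{Laz16} let the radius shrink and obtained \eqref{eq:VM} itself. He corrects the initial field by static Coulomb fields, whereas \eqref{eq:data} uses comoving ones.

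More is known about instantaneous forces. Hauray and Jabin \cite{HJ07} used time averages of the force to treat mild singularities. For the three-dimensional Coulomb force without noise, a cut-off at $N^{-c}$ is admissible for $c<1/3$ by \cite{LP17}, and for $c<5/12$ by Feistl-Held and Pickl \cite{FP25}. Duality methods now remove the cut-off for the planar Coulomb force \cite{DJ26} and for all sub-Coulomb forces in three dimensions \cite{NN26}. With velocity noise, unregularized repulsive forces are treated in \cite{BJS22,FW26,JW26}. The arguments without cut-off work with the Liouville or Kolmogorov equation of a finite-dimensional system with pair forces. System \eqref{eq:IPS} has no such description: eliminating the field leaves a delay equation in which accelerations act as sources.

\subsection{Further Directions and Open Problems}

We do not treat the noiseless system for $r\le N^{-1/3}$, where step iii) has no substitute. For $r$ of order $1/N$, the comoving field contributes to the inertia at leading order \cite{Spo04}, so one expects a limit with a different relation between velocity and momentum. It is also natural to ask whether, after a possible loss of regularity, the limit points are weak solutions in the sense of \cite{DL89}.

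\subsection{Structure of the Paper}

Section~\ref{sec:prelim} concerns the field of one charge, and ends with the integral estimates of step i). Section~\ref{sec:test} carries out steps ii) and iii). Section~\ref{sec:poc} contains step iv), the noiseless case and the proof of Theorem~\ref{thm:main}.

\subsection{Notation, Conventions and Setup}

\begin{itemize}[leftmargin=6mm]
\item $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the norm and pairing of $L^2$, and $\Pi(E,B):=E$. The free Maxwell group $U_t$ is unitary on $L^2(\RR^3;\RR^6)$.
\item We have $v=\nabla\gamma$, $0\le\Delta\gamma\le3$, $|\cL(p)F|\le2|F|$, $\dv_p\cL(p)F=0$ and $v(p)\cdot\cL(p)F=v(p)\cdot\Pi F$. The map $v$ is $1$-Lipschitz and all its derivatives are bounded.
\item $[y]_\beta$ is the $\beta$-H\"older seminorm of a path $y$. Hitting times are taken in $[0,T]$, with $\inf\emptyset=\infty$. Filtrations satisfy the usual conditions.
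\item $\eps:=1/(Nr)$ and $\ell:=\log N$.
\item Constants $C$ may depend on $T,\chi,f_0,F,\eta,m$, but not on $N,r,\sigma$. We write $a\lesssim b$ for $a\le Cb$, and $a\lessapprox b$ for $a\le C\ell^Cb$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Retarded fields and the self-force}

A \emph{worldline} is a continuous path $Z=(X,P)$ with $\dot X=v(P)$. We always extend it to $s<0$ by $P_s=P_0$ and $X_s=X_0+sv(P_0)$. Let $\Phi_t[Z]$ solve Maxwell's equations with current $v(P_t)\chi_r(\cdot-X_t)$ and initial value $\chi_r*S_{P_0}(\cdot-X_0)$. By linearity, the field in \eqref{eq:IPS} is
\begin{equation}\label{eq:superpose}
F^N_t=\chi_r*U_tF^{\rm in}+\frac1N\sum_{i=1}^N\Phi_t[Z^i].
\end{equation}

Write $\Phi^\psi=\Phi$ if $\psi=\chi$, and $\Phi^\psi=\chi_r*\Phi$ if $\psi=\chi*\chi$. In both cases let $\mathsf G(u,y)$, $u\ge0$, solve the wave equation with data $(0,\psi)$, and put
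\[
\mathsf K(u,y,\xi):=(-\nabla\mathsf G-\xi\,\partial_u\mathsf G,\ \nabla\mathsf G\times\xi)(u,y),\qquad|\xi|\le1.
\]
By Kirchhoff's formula, $\mathsf K$ vanishes unless $|u-|y||\le1$, and $\mathsf K$ and each of its derivatives are $O((1+u)^{-1})$. Differentiating the retarded potentials of the extended worldline, cf.\ \cite[Ch.~2]{Spo04}, gives
\begin{equation}\label{eq:retarded}
\Phi^\psi_t[Z](y)=\frac1{r^2}\int_0^\infty\mathsf K\Big(u,\frac{y-X_{t-ru}}r,v(P_{t-ru})\Big)\dd u.
\end{equation}
For uniform motion with momentum $p$, this equals $\psi_r*S_p(y-X_t)$. Since $|S_p(y)|\le\gamma(p)|y|^{-2}$, we have
\begin{equation}\label{eq:soliton}
|\psi_r*S_p(y)|\lesssim\gamma(p)(r+|y|)^{-2}.
\end{equation}

The next bound requires no derivative of the momentum.

\begin{lem}\label{lem:field}
Let $Z$ be a worldline on $[0,t]$, $t\le T$. Suppose that $\gamma(P)\le\Gamma$, and that $|P_s-P_{s'}|\le\omega$ whenever $|s-s'|\le r$. Then, with $R=r+|y-X_t|$,
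\[
|\Phi^\psi_t[Z](y)|\lesssim\Gamma^8\Big(\frac1{R^2}+\frac\omega{rR}\one_{|y-X_t|\le2T+1}\Big).
\]
\end{lem}

\begin{proof}
Set $\kappa=1/(2\Gamma^2)$, so that $|v(P)|\le1-\kappa$. The function $u\mapsto u-|y-X_{t-ru}|/r$ is increasing, with slope in $[\kappa,2]$. It has a unique zero $u_*\ge|y-X_t|/(2r)$, and the integrand in \eqref{eq:retarded} vanishes unless $|u-u_*|\le1/\kappa$.

Let $Z'$ be the uniform motion which agrees with $Z$ at time $t-ru_*$. It has the same $u_*$, so its integrand also vanishes outside this interval. Inside it,
\[
|P_{t-ru}-P'|\lesssim\frac\omega\kappa,\qquad\frac{|X_{t-ru}-X'_{t-ru}|}r\lesssim\frac\omega{\kappa^2},\qquad 1+u\ge\frac\kappa2(1+u_*)\ge\frac{\kappa R}{4r}.
\]
The derivative bounds on $\mathsf K$ now give $|\Phi_t^\psi[Z](y)-\Phi_t^\psi[Z'](y)|\lesssim\kappa^{-4}\omega/(rR)$. If $|y-X_t|>2T+1$, then $|y-X_0|>t+r$. In that case only negative times contribute, $Z=Z'$ at those times, and the difference is zero. Finally $|y-X'_t|\ge\kappa ru_*$, so \eqref{eq:soliton} gives $|\Phi_t^\psi[Z'](y)|\lesssim\Gamma\kappa^{-2}R^{-2}$.
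\end{proof}

Now take $\psi=\chi*\chi$ and $L:=2\ell^2$. For $\pi\in C([0,L];\RR^3)$ define
\[
\Psi(\pi):=\int_0^L\cL(\pi_0)\,\mathsf K\Big(u,\int_0^uv(\pi_a)\dd a,\,v(\pi_u)\Big)\dd u.
\]
If $\gamma(P)\le\ell$ up to time $t$ and $y=X_t$, then the integrand in \eqref{eq:retarded} vanishes for $u>L$. The self-force is therefore
\begin{equation}\label{eq:self}
\frac1N\cL(P_t)(\chi_r*\Phi_t[Z])(X_t)=\frac\eps r\,\Psi(P_{t-r\,\cdot}).
\end{equation}
The map $\Psi$ is smooth for the supremum norm, and for large $N$ the chain rule gives $\|D^k\Psi\|\le C_kL^{k+1}$. We identify $p\in\RR^3$ with the constant path. Since $S_p$ is odd and $\psi$ is even,
\begin{equation}\label{eq:Psi0}
\Psi(p)=0\quad\text{if }\gamma(p)\le\ell.
\end{equation}

\subsection{Energy balance and mean field characteristics}\label{sec:char}

If a field $\mathsf F\in C([0,T];L^2)$ solves Maxwell's equations with current $J\in L^1([0,T];L^2)$, then
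\begin{equation}\label{eq:energy}
\tfrac12\|\mathsf F_t\|^2=\tfrac12\|\mathsf F_0\|^2-\int_0^t\langle J_s,\Pi\mathsf F_s\rangle\dd s.
\end{equation}
By the \emph{reduced system} we mean \eqref{eq:IPS} and \eqref{eq:data} with particle $1$ deleted and the factor $1/N$ kept.

\begin{lem}\label{lem:wp}
For all continuous driving paths, \eqref{eq:IPS} has a unique solution, which is a non-anticipating function of them. For Brownian driving paths,
\begin{equation}\label{eq:apriori}
\EE\|F^N_0-F_0\|^2\lesssim r^2+\eps,\qquad\|F^N_t-F_t\|^2\lesssim1+\|F^N_0-F_0\|^2+|\mathsf m_t|^2,
\end{equation}
where $\mathsf m$ is a martingale with $\EE|\mathsf m_t|^2\le T/N$. The same holds for the reduced system.
\end{lem}

\begin{proof}
The variables $(X^i,P^i-\sigma W^i,F^N)$ solve a semilinear equation in $\RR^{6N}\times L^2$ whose non-linearity is Lipschitz on bounded sets. The bound $\|F^N_t\|\le\|F^N_0\|+t\|\chi_r\|$ excludes blow-up.

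The fields $\chi_r*S_{P_0^i}(\cdot-X^i_0)$ are i.i.d., and by \eqref{eq:soliton} their squared norms are $O(1/r)$. Moreover $\EE F^N_0=\chi_r*F_0$ and $\|\chi_r*F_0-F_0\|\lesssim r$. This proves the first bound; deleting one particle changes $F_0^N$ by $O(N^{-1}r^{-1/2})$.

By \eqref{eq:energy} and It\^o's formula, the increment of $\frac12\|F^N\|^2+\frac1N\sum_i\gamma(P^i)$ over $[0,t]$ equals
\[
\mathsf m_t+\frac{\sigma^2}{2N}\sum_i\int_0^t\Delta\gamma(P^i_s)\dd s,\qquad\mathsf m_t:=\frac\sigma N\sum_i\int_0^tv(P^i_s)\cdot\dd W^i_s.
\]
The second bound follows from $|\mathsf m_t|\le1+|\mathsf m_t|^2$.
\end{proof}

For a continuous path $\bar w$ with $\bar w_0=0$, let $\bar\varphi^{\bar w}_t$ be the flow of
\begin{equation}\label{eq:char}
\dd x=v(p)\dd t,\qquad\dd p=\cL(p)F_t(x)\dd t+\dd\bar w.
\end{equation}
The drift is bounded, Lipschitz and divergence free. Hence the flow preserves volume and is bi-Lipschitz, uniformly in $\bar w$. It follows that $f^{\bar w}_t:=f_0\circ(\bar\varphi^{\bar w}_t)^{-1}$ is bounded and Lipschitz, with support in $\{|x|\le C,\ |p-\bar w_t|\le C\}$. The current $j^{\bar w}_t:=\int vf^{\bar w}_t\dd p$ is then bounded, Lipschitz and supported in a fixed ball, again uniformly in $\bar w$ and $t$. The same is true of $j_t=\EE j^{\bar\sigma W^1}_t$ and of $\rho_t$.

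\subsection{Sewing and integral estimates}\label{sec:sewing}

We use the sewing lemma in the following form \cite{Gub04,FLP06}.

\begin{lem}\label{lem:sewing}
Let $\delta>0$. Let $A_{s,t}\in\RR^k$, $a\le s\le t\le b$, be continuous, with $|A_{s,t}-A_{s,u}-A_{u,t}|\le K|t-s|^{1+\delta}$ for $s\le u\le t$. Then the Riemann sums of $A$ over partitions of $[s,t]$ converge as the mesh tends to zero, and the limit differs from $A_{s,t}$ by at most $C_\delta K|t-s|^{1+\delta}$.
\end{lem}

\begin{convention}\label{conv}
From here to the end of Section~\ref{sec:noisy}, $\sigma>0$, $\err\le N^{-\eta}$, and $N$ exceeds a large constant. We set
\[
\delta:=\frac\eta8,\qquad\beta:=\frac12-\delta,\qquad\Lambda:=\ell^{2/3},\qquad\vartheta:=N^{4\delta}\eps,\qquad\hat\err:=N^{4\delta}\err.
\]
A path $w:[0,T]\to\RR^3$ is called \emph{admissible} if $w_0=0$ and $[w]_\beta\le\Lambda$.
\end{convention}

Under this convention $r\ge1/N$ and $1/N\le\eps\le\vartheta\le\sigma^{-2}\vartheta\le\hat\err\le N^{-\eta/2}$. In particular, a bound $a\lessapprox\eps r^{-3\delta}$ implies $a\le\vartheta$.

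Let $C^\beta_0$ be the Banach space of $\beta$-H\"older paths $y:[0,T]\to\RR^3$ with $y_0=0$, extended by zero to negative times. Let $\cI$ denote integration from time $0$. The self-force, linearized at the constant momentum $p$, is the operator
\[
(\cT_py)(t):=\frac\eps r\,D\Psi(p)\big[a\mapsto y_{t-ra}-y_t\big].
\]

\begin{lem}\label{lem:proxy}
For every admissible $w$, the equation
\begin{equation}\label{eq:proxy}
\Theta(\cdot,p)=\cT_p\big(w+\cI\Theta(\cdot,p)\big),\qquad p\in\RR^3,
\end{equation}
has a solution $\Theta=\Theta^w$ which is measurable and non-anticipating in $w$. For $k\le2$, the derivative $D^k_p\Theta$ is continuous in $(t,p)$, and
\begin{equation}\label{eq:proxybounds}
|D^k_p\Theta(t,p)|\lessapprox\eps r^{\beta-1},\qquad\Big|\int_s^tD^k_p\Theta(u,p)\dd u\Big|\lessapprox\eps r^{-3\delta}|t-s|^{\frac12+2\delta}.
\end{equation}
\end{lem}

\begin{proof}
For $y\in C_0^\beta$ and $a\in[0,L]$ we have $|y_{t-ra}-y_t|\le(rL)^\beta[y]_\beta$ and
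\[
\Big|\int_s^t(y_{u-ra}-y_u)\dd u\Big|=\Big|\int_{-ra}^0(y_{s+u}-y_{t+u})\dd u\Big|\le rL\,[y]_\beta|t-s|^\beta.
\]
Together with the bounds on $D^{k+1}\Psi$, these give, uniformly in $p$,
\begin{equation}\label{eq:Tbounds}
\|D^k_p\cT_py\|_\infty\lessapprox\eps r^{\beta-1}[y]_\beta,\qquad[\cI D^k_p\cT_py]_\beta\lessapprox\eps[y]_\beta.
\end{equation}
Thus $\cI\cT_p$ and its first two derivatives in $p$ have norm at most $1/2$ on $C^\beta_0$. The Neumann series $Y(p):=\sum_{n\ge0}(\cI\cT_p)^nw$ converges, is non-anticipating, and satisfies $[D^k_pY(p)]_\beta\lesssim\Lambda$. Put $\Theta(\cdot,p):=\cT_pY(p)$. Then $Y(p)=w+\cI\Theta(\cdot,p)$, which gives \eqref{eq:proxy}.

By \eqref{eq:Tbounds} we obtain the first bound in \eqref{eq:proxybounds}, as well as $|\int_s^tD^k_p\Theta\dd u|\lessapprox\eps|t-s|^\beta$. The second bound follows from the former when $|t-s|\le r$, and from the latter when $|t-s|\ge r$.
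\end{proof}

\begin{prop}\label{prop:integral}
Let $w$ be admissible, $[a,b]\subset[0,T]$ and $\|G\|_{L^2(a,b)}\le\Lambda$. Suppose that on $[a,b]$
\[
\dd p_t=\big(G_t+\Theta(t,p_t)\big)\dd t+\dd w_t.
\]
\begin{enumerate}[label=\roman*)]
\item For all $[s,t]\subset[a,b]$,
\[
\Big|\int_s^t\Theta(u,p_u)\dd u\Big|+\Big|\int_s^t\dv_p\Theta(u,p_u)\dd u\Big|\le\vartheta.
\]
\item Suppose also that $a=0$ and $\gamma(p)\le\ell$, and set $p_s=p_0$ for $s<0$. Then $|p_s-p_{s'}|\lessapprox r^\beta$ whenever $|s-s'|\le rL$, and
\[
\int_0^b\Big|\frac\eps r\Psi(p_{t-r\,\cdot})-\Theta(t,p_t)\Big|^2\dd t\le\vartheta^2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
i) Since $\Theta$ is bounded, $[p]_\beta$ is finite. Consider the germ $A_{s,t}=\int_s^t\Theta(u,p_s)\dd u$. By \eqref{eq:proxybounds},
\[
|A_{s,t}|\lessapprox\eps r^{-3\delta}|t-s|^{\frac12+2\delta},\qquad|A_{s,t}-A_{s,u}-A_{u,t}|\lessapprox\eps r^{-3\delta}[p]_\beta|t-s|^{1+\delta}.
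\]
By continuity of $\Theta$, its Riemann sums converge to the increments of $Q_t:=\int_a^t\Theta(u,p_u)\dd u$. Lemma~\ref{lem:sewing} gives $[Q]_\beta\lessapprox\eps r^{-3\delta}(1+[p]_\beta)$, while the equation gives $[p]_\beta\le C\Lambda+[Q]_\beta$. For large $N$ we can absorb, and we find $[p]_\beta\lesssim\Lambda$ and $[Q]_\beta\lessapprox\eps r^{-3\delta}$. With $[p]_\beta$ now bounded, the germ $\int_s^t\dv_p\Theta(u,p_s)\dd u$ is handled in the same way.

ii) The equation bounds the increment of $p$ over a time $rL$ by $\Lambda(rL)^{1/2}+rL\|\Theta\|_\infty+\Lambda(rL)^\beta\lessapprox r^\beta$. Fix $t$. By \eqref{eq:Psi0} and Taylor's formula at the constant path $p_t$,
\[
\big|\Psi(p_{t-r\,\cdot})-D\Psi(p_t)[p_{t-r\,\cdot}-p_t]\big|\lessapprox r^{2\beta}.
\]
Let $Y=w+\cI\Theta(\cdot,p_t)$, with the momentum frozen at $p_t$. By \eqref{eq:proxy}, $\Theta(t,p_t)=\frac\eps rD\Psi(p_t)[Y_{t-r\,\cdot}-Y_t]$. For $s\in[t-rL,t]$,
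\[
(p_t-p_s)-(Y_t-Y_s)=\int_{s\vee0}^t\big(G_u+\Theta(u,p_u)-\Theta(u,p_t)\big)\dd u,
\]
and here $|\Theta(u,p_u)-\Theta(u,p_t)|\lessapprox\eps r^{2\beta-1}$. Combining these facts,
\[
\Big|\frac\eps r\Psi(p_{t-r\,\cdot})-\Theta(t,p_t)\Big|\lessapprox\eps r^{-2\delta}+\frac\eps r\int_{(t-rL)\vee0}^t|G_u|\dd u.
\]
By Young's convolution inequality, the right side has $L^2(0,b)$-norm $\lessapprox\eps r^{-2\delta}$.
\end{proof}

\section{The equations with a prescribed field}\label{sec:test}

\subsection{A Priori and Stability Estimates for a Test Charge}

Fix an admissible path $w$ and a field $\mathsf H\in C([0,T];C^2_b\cap L^2)$, and set $\Xi:=\mathsf H-F$. No constant below depends on $\mathsf H$ or $w$. The \emph{test charge} obeys
\begin{equation}\label{eq:test}
\dd x=v(p)\dd t,\qquad\dd p=\big(\cL(p)\mathsf H_t(x)+\Theta^w(t,p)\big)\dd t+\dd w.
\end{equation}
This equation has no memory. It generates a flow $\varphi_t$ of $C^1$-diffeomorphisms of $\RR^6$, and by Liouville's formula the Jacobian along a trajectory $z_t=(x_t,p_t)$ is
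\[
J_t=\exp\int_0^t\dv_p\Theta(s,p_s)\dd s.
\]
We call a trajectory \emph{tame on $[a,b]$} if $\int_a^b|\Xi_s(x_s)|^2\dd s\le1$.

\begin{lem}\label{lem:tame}
Let $z$ be tame on $[a,b]$. Then $G:=\cL(p)\mathsf H(x)$ satisfies $\|G\|_{L^2(a,b)}\lesssim1$, and for $[s,t]\subset[a,b]$
\begin{equation}\label{eq:tame}
|(p_t-w_t)-(p_s-w_s)|\lesssim1,\qquad|\log(J_t/J_s)|\le\vartheta.
\end{equation}
If $\bar z$ solves \eqref{eq:char} and agrees with $z$ at time $a$ or at time $b$, then
\begin{equation}\label{eq:compare}
\sup_{t\in[a,b]}|z_t-\bar z_t|^2\lesssim\int_a^b|\Xi_s(x_s)|^2\dd s+\vartheta^2+\|w-\bar w\|_\infty^2.
\end{equation}
\end{lem}

\begin{proof}
We have $|G_s|\le2\|F\|_\infty+2|\Xi_s(x_s)|$. So Proposition~\ref{prop:integral}~i) applies and gives \eqref{eq:tame}. The path $z$ solves \eqref{eq:char} with the additional forcing
\[
\int\cL(p_s)\Xi_s(x_s)\dd s+\int\Theta(s,p_s)\dd s+(w-\bar w)
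\]
in the momentum. The squared increments of this forcing are bounded by the right side of \eqref{eq:compare}. The drift of \eqref{eq:char} is Lipschitz, so Gr\"onwall's lemma, forward or backward in time, concludes the proof.
\end{proof}

For the trajectory starting from $z$ at time $0$, put $e_t(z):=\int_0^t|\Xi_s(x_s)|^2\dd s$. Let $g_t$ be the density of the image of $\one_{e_t<1}f_0\dd z$ under $\varphi_t$.

\begin{prop}\label{prop:stability}
Let $\|w-\bar w\|_\infty\le1$. There is a constant $C_0$ such that $g_t\le C_0$, and such that $g_t$ and $f^{\bar w}_t$ vanish outside $O_t:=\{|x|\le C_0,\ |p-w_t|\le C_0\}$. Moreover,
\begin{align}
\int(1\wedge e_t)f_0\dd z&\lesssim\int_0^t\|\Xi_s\|^2\dd s,\label{eq:exit}\\
\|g_t-f^{\bar w}_t\|^2&\lesssim\int_0^t\|\Xi_s\|^2\dd s+\vartheta^2+\|w-\bar w\|^2_\infty.\label{eq:L2}
\end{align}
\end{prop}

\begin{proof}
We have $g_t(\varphi_t(z))=\one_{e_t(z)<1}f_0(z)/J_t(z)$. The first assertion therefore follows from \eqref{eq:tame}, $|v|\le1$ and Section~\ref{sec:char}. Next,
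\[
1\wedge e_t(z)=\int_0^t\one_{e_s(z)<1}|\Xi_s(x_s)|^2\dd s.
\]
On $O_0\cap\{e_s<1\}$ the map $\varphi_s$ is injective, has Jacobian at least $1/2$, and takes values in $\{|p-w_s|\le C\}$. Changing variables for each $s$, we obtain
\[
\int_{O_0}(1\wedge e_t)\dd z\lesssim\int_0^t\|\Xi_s\|^2\dd s,
\]
which gives \eqref{eq:exit}. The same argument runs backward from time $t$, with $e_t-e_s$ in place of $e_s$ and $\varphi_s\circ\varphi_t^{-1}$ in place of $\varphi_s$. It yields
\begin{equation}\label{eq:back}
\int_{O_t}\big(1\wedge e_t(\varphi_t^{-1}(z'))\big)\dd z'\lesssim\int_0^t\|\Xi_s\|^2\dd s.
\end{equation}
Let $z'=\varphi_t(z)$. We claim that
\[
|g_t(z')-f^{\bar w}_t(z')|^2\lesssim\big(1\wedge e_t(z)\big)+\vartheta^2+\|w-\bar w\|_\infty^2.
\]
If $e_t(z)\ge1$, this holds because both densities are bounded. Otherwise the two values are $f_0(z)/J_t(z)$ and $f_0((\bar\varphi_t^{\bar w})^{-1}(z'))$. The claim then follows from \eqref{eq:tame}, the Lipschitz continuity of $f_0$, and \eqref{eq:compare} for trajectories which agree at time $t$. Integrating over $O_t$ and using \eqref{eq:back} proves \eqref{eq:L2}.
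\end{proof}

\subsection{Decoupling Estimates for the Particle System}\label{sec:decouple}

We now construct the particle system from the reduced system and a test charge. On a filtered space with probability $\QQ$, take i.i.d.\ variables $Z_0^i$ of law $f_0$ and independent Brownian motions $\tilde W^i$, $i\le N$. Let $((\tilde Z^i)_{i\ge2},\tilde F)$ solve the reduced system driven by $(\tilde W^i)_{i\ge2}$, and set
\[
\tilde\cD_t:=\tilde F_t-F_t,\qquad\tilde\cE(t):=\EE_\QQ\|\tilde\cD_t\|^2.
\]
Let $\zeta$ be the first time $t$ at which the $\beta$-H\"older seminorm of $\tilde W^1$ on $[0,t]$ exceeds $\Lambda$. By Fernique's theorem, $\QQ(\zeta\le T)\le Ce^{-\Lambda^2/C}\le1/N$. We apply the previous subsection with
\[
w=\sigma\tilde W^1_{\cdot\wedge\zeta},\qquad\bar w=\bar\sigma\tilde W^1_{\cdot\wedge\zeta},\qquad\mathsf H=\chi_r*\tilde F.
\]
Then $w$ is admissible, and
\begin{equation}\label{eq:Xi}
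\|w-\bar w\|_\infty^2\le\hat\err,\qquad\|\Xi_t\|\le\|\tilde\cD_t\|+Cr.
\end{equation}
Define the adapted processes $\tilde Z^1_t:=\varphi_t(Z^1_0)$ and $e_t:=e_t(Z^1_0)$. Let $\cG$ be generated by $(Z^i_0)_{i\ge2}$ and by all the $\tilde W^i$. The flow $\varphi$ is $\cG$-measurable, and $Z^1_0$ is independent of $\cG$. By Proposition~\ref{prop:stability}, every $\cG$-measurable random function $h\ge0$ on $\RR^3$ satisfies
\begin{equation}\label{eq:nonconc}
\EE_\QQ\big[\one_{e_t<1}h(\tilde X^1_t)\,\big|\,\cG\big]=\iint h(x)g_t(x,p)\dd x\dd p\lesssim\int h\dd x.
\end{equation}

The forces by which this system differs from \eqref{eq:IPS} are
\[
u^i_t:=\frac1N\cL(\tilde P^i_t)\big(\chi_r*\Phi_t[\tilde Z^1]\big)(\tilde X^i_t)-\one_{i=1}\Theta(t,\tilde P^1_t),\qquad i\le N.
\]
They are adapted and, for fixed $N$ and $r$, bounded. Set $\tau_0:=\zeta\wedge\inf\{t:e_t\ge1\}$. Let $M$ be the stochastic exponential of $\sigma^{-1}\sum_i\int_0^{\cdot\wedge\tau_0}u^i\cdot\dd\tilde W^i$, and define
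\[
\tau:=\tau_0\wedge\inf\{t:|M_t-1|\ge\tfrac12\},\qquad\PP:=M_{\tau\wedge T}\,\QQ,\qquad W^i:=\tilde W^i-\frac1\sigma\int_0^{\cdot\wedge\tau}u^i_s\dd s.
\]
Then $\frac12\QQ\le\PP\le\frac32\QQ$. By Girsanov's theorem, under $\PP$ the $W^i$ are independent Brownian motions, independent of the initial data, whose law is unchanged.

Let $((Z^i)_{i\le N},F^N)$ solve \eqref{eq:IPS} and \eqref{eq:data} on the whole of $[0,T]$, driven by these $W^i$. Under $\PP$ this is the system of Theorem~\ref{thm:main}; in particular it is exchangeable. By \eqref{eq:superpose} and the definition of $u^i$, the worldlines $\tilde Z^i$ solve the same equations up to time $\tau$. Uniqueness gives
\begin{equation}\label{eq:agree}
Z^i_t=\tilde Z^i_t,\qquad F^N_t=\tilde F_t+\frac1N\Phi_t[\tilde Z^1]\qquad\text{for }t\le\tau\wedge T.
\end{equation}
From now on $\EE$ denotes expectation under $\PP$.

\begin{prop}\label{prop:decouple}
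For $t\le\tau_0\wedge T$,
\begin{equation}\label{eq:before}
\gamma(\tilde P^1_t)\lesssim\Lambda,\qquad\frac1N\|\Phi_t[\tilde Z^1]\|^2\le\vartheta,\qquad\int_0^t|u^1_s|^2\dd s\le\vartheta^2.
\end{equation}
Moreover, with $q(t):=\QQ(\tau\le t)$,
\begin{equation}\label{eq:q}
\EE_\QQ|M_{\tau\wedge T}-1|^2\lesssim\hat\err,\qquad q(t)\lesssim\hat\err+\int_0^t\tilde\cE(s)\dd s.
\end{equation}
\end{prop}

\begin{proof}
The test charge is tame on $[0,\tau_0\wedge T]$. By \eqref{eq:tame}, $\gamma(\tilde P^1)\le C\Lambda\le\ell$ there. Hence Proposition~\ref{prop:integral}~ii) applies, and with \eqref{eq:self} it gives the bound on $u^1$. It also allows us to use Lemma~\ref{lem:field} with $\Gamma=\ell$ and $\omega\lessapprox r^\beta$. For $t\le\tau_0\wedge T$ we get
\[
|\Phi^\psi_t[\tilde Z^1](y)|\lessapprox h_r(y-\tilde X^1_t),\qquad h_r(y):=\frac1{(r+|y|)^2}+\frac{r^{\beta-1}}{r+|y|}\one_{|y|\le2T+1}.
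\]
Since $\|h_r\|^2\lesssim r^{-1-2\delta}$, this completes \eqref{eq:before}.

For $i\ge2$, the position $\tilde X^i_t$ is $\cG$-measurable. So \eqref{eq:nonconc} gives $\EE_\QQ[\one_{t<\tau_0}|u^i_t|^2]\lessapprox N^{-2}r^{-1-2\delta}$, whatever the reduced system does. By It\^o's isometry and $M_{\cdot\wedge\tau}\le3/2$,
\[
\EE_\QQ|M_{\tau\wedge T}-1|^2\le\frac9{4\sigma^2}\sum_{i=1}^N\EE_\QQ\int_0^{\tau_0\wedge T}|u^i_t|^2\dd t\lesssim\frac\vartheta{\sigma^2}\le\hat\err.
\]
Finally, on $\{\tau\le t\}$ we have $\zeta\le T$, or $e_t\ge1$, or $|M_{\tau\wedge T}-1|=1/2$. The bound on $q$ follows from Markov's inequality, \eqref{eq:exit} and \eqref{eq:Xi}.
\end{proof}

\section{Mean Field Convergence and Propagation of Chaos}\label{sec:poc}

\subsection{Propagation of Chaos with Noise}\label{sec:noisy}

We keep the setting of Section~\ref{sec:decouple}, and write $\cD_t:=F^N_t-F_t$ and $\cE(t):=\EE\|\cD_t\|^2$.

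\begin{thm}\label{thm:noisy}
Under Assumption~\ref{ass:main} and Convention~\ref{conv},
\[
\sup_{t\le T}\cE(t)+\EE\Big[1\wedge\sup_{t\le T}|Z^1_t-\bar Z^1_t|^2\Big]\lesssim e^{C\Lambda}\hat\err.
\]
\end{thm}

\begin{proof}
We first compare the two energies. On $\{t<\tau\}$, \eqref{eq:agree} and \eqref{eq:before} give $\|\tilde\cD_t\|^2\le2\|\cD_t\|^2+2\vartheta$. On $\{\tau\le t\}$ we use \eqref{eq:apriori} for the reduced system. Since $\QQ\le2\PP$, we obtain
\begin{equation}\label{eq:tildeE}
\tilde\cE(t)\lesssim\cE(t)+q(t)+\hat\err.
\end{equation}
Next we apply \eqref{eq:energy} to $\cD$. By exchangeability,
\begin{equation}\label{eq:balance}
\tfrac12\cE(t)=\tfrac12\cE(0)-\EE\int_0^tI_s\dd s,\qquad I_s:=v(P^1_s)\cdot(\chi_r*\Pi\cD_s)(X^1_s)-\langle j_s,\Pi\cD_s\rangle.
\end{equation}
We split this time integral at $\tau\wedge t$.

\emph{Step 1: after $\tau$.} By It\^o's formula and optional stopping,
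\begin{align*}
-\EE\int_{\tau\wedge t}^tv(P^1_s)\cdot(\chi_r*E^N_s)(X^1_s)\dd s
&=\EE\big[\gamma(P^1_{\tau\wedge t})-\gamma(P^1_t)\big]+\frac{\sigma^2}2\EE\int_{\tau\wedge t}^t\Delta\gamma(P^1_s)\dd s\\
&\le\EE\big[\one_{\tau\le t}\big(\gamma(P^1_\tau)+\tfrac32T\big)\big]\le C\Lambda q(t),
\end{align*}
where we used \eqref{eq:before}. The remaining terms of $I_s$ are bounded by $\|F\|_\infty+\|j_s\|\,\|\cD_s\|\lesssim1+\|\cD_s\|^2$. Therefore
\begin{equation}\label{eq:after}
-\EE\int_{\tau\wedge t}^tI_s\dd s\le C\Lambda q(t)+C\int_0^t\cE(s)\dd s.
\end{equation}

\emph{Step 2: the own field before $\tau$.} Write $\Phi_s=\Phi_s[\tilde Z^1]$. For $s<\tau$, \eqref{eq:agree} gives $I_s=\tilde I_s+I^{\rm own}_s$, where
\begin{align*}
\tilde I_s&:=v(\tilde P^1_s)\cdot(\chi_r*\Pi\tilde\cD_s)(\tilde X^1_s)-\langle j_s,\Pi\tilde\cD_s\rangle,\\
I^{\rm own}_s&:=\tfrac1Nv(\tilde P^1_s)\cdot(\chi_r*\Pi\Phi_s)(\tilde X^1_s)-\tfrac1N\langle j_s,\Pi\Phi_s\rangle.
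\end{align*}
By \eqref{eq:energy}, the first term of $I^{\rm own}_s$ is $-\frac1{2N}\frac{\dd}{\dd s}\|\Phi_s\|^2$. The second is $O(N^{-1}(1+\|\Phi_s\|^2))$. Hence, by \eqref{eq:before},
\begin{equation}\label{eq:own}
\Big|\int_0^{\tau\wedge t}I^{\rm own}_s\dd s\Big|\lesssim\vartheta.
\end{equation}

\emph{Step 3: the other fields before $\tau$.} By \eqref{eq:nonconc}, $\EE_\QQ[\one_{e_s<1}|\tilde I_s|^2]\lesssim\tilde\cE(s)$. Since $\{s<\tau\}\subset\{e_s<1\}$, the Cauchy--Schwarz inequality and \eqref{eq:q} give
\begin{equation}\label{eq:swap}
\begin{split}
\big|\EE[\one_{s<\tau}\tilde I_s]-\EE_\QQ[\one_{e_s<1}\tilde I_s]\big|
&=\big|\EE_\QQ\big[(M_{\tau\wedge T}\one_{s<\tau}-1)\one_{e_s<1}\tilde I_s\big]\big|\\
&\lesssim\tilde\cE(s)+q(s)+\hat\err.
\end{split}
\end{equation}
Conditioning on $\cG$, we find
\begin{align*}
\EE_\QQ[\one_{e_s<1}\tilde I_s]
&=\EE_\QQ\iint v(p)\cdot(\chi_r*\Pi\tilde\cD_s)(x)\,(g_s-f^{\bar w}_s)(x,p)\dd x\dd p\\
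&\quad+\EE_\QQ\langle\chi_r*j^{\bar w}_s-j_s,\Pi\tilde\cD_s\rangle+\EE_\QQ\big[\one_{e_s\ge1}\langle j_s,\Pi\tilde\cD_s\rangle\big].
\end{align*}
Both densities are supported in $O_s$, so the double integral is $O(\|\tilde\cD_s\|\,\|g_s-f^{\bar w}_s\|)$. We estimate it by \eqref{eq:L2} and \eqref{eq:Xi}.

In the second term, $\bar w$ and $\tilde\cD_s$ are independent under $\QQ$, so $j^{\bar w}_s$ may be replaced by its mean. By Section~\ref{sec:char},
\[
\|\chi_r*\EE_\QQ j^{\bar w}_s-j_s\|\lesssim\QQ(\zeta\le T)+r\lesssim\hat\err^{1/2}.
\]
The third term is $O((q(s)\tilde\cE(s))^{1/2})$. Together with \eqref{eq:swap}, these bounds give
\begin{equation}\label{eq:others}
\big|\EE[\one_{s<\tau}\tilde I_s]\big|\lesssim\hat\err+q(s)+\tilde\cE(s)+\int_0^s\tilde\cE(u)\dd u.
\end{equation}

\emph{Step 4: conclusion.} Insert \eqref{eq:after}, \eqref{eq:own} and \eqref{eq:others} into \eqref{eq:balance}, and then use \eqref{eq:apriori}, \eqref{eq:q} and \eqref{eq:tildeE}. The bounded function $\mathsf y:=\cE+\tilde\cE+q$ satisfies
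\[
\mathsf y(t)\le C\Lambda\Big(\hat\err+\int_0^t\mathsf y(s)\dd s\Big).
\]
By Gr\"onwall's lemma, $\mathsf y\lesssim e^{C\Lambda}\hat\err$ on $[0,T]$.

On $\{\tau>T\}$, the path $Z^1=\tilde Z^1$ is tame on $[0,T]$ and $w=\sigma W^1+\int_0^\cdot u^1\dd s$. We apply \eqref{eq:compare} to $\bar z=\bar Z^1$, whose driving path is $\bar\sigma W^1$. With \eqref{eq:before} this gives
\[
\sup_{t\le T}|Z^1_t-\bar Z^1_t|^2\lesssim(1\wedge e_T)+\vartheta^2+|\sigma-\bar\sigma|^2\|W^1\|^2_\infty.
\]
By \eqref{eq:exit} and \eqref{eq:Xi}, the right side has expectation $O(e^{C\Lambda}\hat\err)$. The complementary event has probability at most $\frac32q(T)$.
\end{proof}

\subsection{Propagation of Chaos without Noise}\label{sec:det}

We now drop Convention~\ref{conv} and work under the hypotheses of Theorem~\ref{thm:main}~iv). Note that taking $r_0$ small forces $N$ to be large. Put
\[
\psi=\chi*\chi,\qquad\lambda:=\log(1/r),\qquad\nu:=r^2+\sqrt{\ell/(Nr)}.
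\]
The momenta $\bar P^i$ are bounded, and their time derivatives are bounded and Lipschitz on $[0,T]$, with deterministic constants. By linearity of Maxwell's equations, $\chi_r*F_t=\chi_r*U_tF^{\rm in}+\EE\Phi_t[\bar Z^1]$. With \eqref{eq:superpose} this gives
\begin{equation}\label{eq:split}
\chi_r*F^N_t-F_t=\frac1N\sum_i\big(\Phi^\psi_t[Z^i]-\Phi^\psi_t[\bar Z^i]\big)+\mathsf R_t,
\end{equation}
where
\[
\mathsf R_t:=\frac1N\sum_i\big(\Phi^\psi_t[\bar Z^i]-\EE\Phi^\psi_t[\bar Z^i]\big)+(\psi_r*F_t-F_t).
\]

\begin{lem}\label{lem:LLN}
With probability at least $1-N^{-m}$, for all $t\le T$ and $y\in\RR^3$,
\begin{equation}\label{eq:LLN}
|\mathsf R_t(y)|\lesssim\nu,\qquad\#\{i:|y-\bar X^i_t|\le3r\}\lesssim Nr^3.
\end{equation}
\end{lem}

\begin{proof}
Since $\psi$ is even, $|\psi_r*F_t-F_t|\lesssim r^2$. Lemma~\ref{lem:field} with $\Gamma\lesssim1$ and $\omega\lesssim r$ gives $|\Phi^\psi_t[\bar Z^i](y)|\lesssim(r+|y-\bar X^i_t|)^{-2}$. As $\rho_t$ is bounded, these i.i.d.\ variables have size $O(r^{-2})$ and variance $O(r^{-1})$. Fix $k\ge1$. By Bernstein's inequality, outside an event of probability $N^{-k}$ their centred average is at most
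\[
C_k\Big(\sqrt{\frac\ell{Nr}}+\frac\ell{Nr^2}\Big)\le2C_k\nu,
\]
where we used $Nr^3\ge N^{3\eta}\ge\ell$. From $\|\Phi_t[\bar Z^i]\|\lesssim r^{-3/2}$ and Maxwell's equations, each summand is Lipschitz in $(t,y)$ with constant $O(r^{-4})$. It is also $O(N^{-2})$ for $|y|\ge N$. A union bound over a net of polynomial size, with $k$ large, proves the first estimate.

For fixed $(t,y)$, the number of $i$ with $|y-\bar X^i_t|\le5r$ is binomial with mean $O(Nr^3)$. It exceeds $CNr^3$ with probability at most $e^{-Nr^3}$. The particles stay in a fixed ball and have speed less than one, so a union bound over a net of mesh $r$ proves the second estimate.
\end{proof}

Suppose that $P$ is $C^1$ on $[0,T]$. Then $\Phi^\psi[Z]=\psi_r*\Phi^0[Z]$, where $\Phi^0$ is the Li\'enard--Wiechert field of a point charge \cite[Ch.~2]{Spo04}. Off the light cone of $(0,X_0)$ it has the form
\begin{equation}\label{eq:LW}
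\Phi^0_t[Z](y)=\frac{\mathsf A(n,P_s)}{\varrho^2}+\frac{\mathsf B(n,P_s)\dot P_s}\varrho,\qquad\varrho=|y-X_s|=t-s,\qquad n=\frac{y-X_s}\varrho.
\end{equation}
Here $s$ is the retarded time, $\dot P_s=0$ for $s<0$, and $\mathsf A,\mathsf B$ are smooth functions on $\mathbb S^2\times\RR^3$. Define
\[
\mathfrak a(t):=\max_i\sup_{0\le s\le t}|\dot P^i_s-\dot{\bar P}^i_s|,\qquad\mathfrak p(t):=\int_0^t\mathfrak a(s)\dd s,\qquad\mathfrak x(t):=r^2+\int_0^t\mathfrak p(s)\dd s,
\]
and set $\mathfrak a=0$ at negative times. Up to time $t$ we have $|P^i-\bar P^i|\le\mathfrak p(t)$ and $|X^i-\bar X^i|\le\mathfrak x(t)$.

\begin{lem}\label{lem:Lip}
Suppose that \eqref{eq:LLN} holds, $\mathfrak a(t)\le1$ and $\mathfrak x(t)\le r$. Then
\[
\|\chi_r*F^N_t-F_t\|_{L^\infty}\lesssim\lambda\,\mathfrak x(t)+\mathfrak p(t)+\nu.
\]
\end{lem}

\begin{proof}
Write $\mathfrak x=\mathfrak x(t)$ and $\mathfrak p=\mathfrak p(t)$. Up to time $t$ all momenta and their derivatives are bounded, so all speeds are at most $1-1/C$. Fix $i$, omit it from the notation, and let $d=|y-\bar X_t|$.

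Suppose first that $d\ge2\mathfrak x$. Then $\varrho,\bar\varrho\in[d/4,Cd]$. The map $s\mapsto t-s-|y-\bar X_s|$ decreases with slope at most $-1/C$, so $|s-\bar s|\lesssim\mathfrak x$. Consequently
\[
|\varrho-\bar\varrho|\lesssim\mathfrak x,\qquad|n-\bar n|\lesssim\mathfrak x/d,\qquad|P_s-\bar P_{\bar s}|\lesssim\mathfrak p+\mathfrak x.
\]
Since $X_0=\bar X_0$, both $s$ and $\bar s$ have the sign of $t-|y-X_0|$. So the jump of the acceleration at time zero does not lie between them. Using only that $\dot{\bar P}$ is Lipschitz, we get $|\dot P_s-\dot{\bar P}_{\bar s}|\le\mathfrak a(t-d/4)+C\mathfrak x$. By \eqref{eq:LW}, $|\Phi^0_t[Z](y)-\Phi^0_t[\bar Z](y)|\lesssim h(d)$, where
\[
h(d):=\one_{d\ge2\mathfrak x}\Big[\mathfrak x\Big(\frac1{d^3}+\frac1d\Big)+\mathfrak p\Big(\frac1{d^2}+\frac1d\Big)+\frac{\mathfrak a(t-d/4)}d\Big].
\]
By \eqref{eq:LLN}, $\frac1N\sum_i\psi_r(\cdot-\bar X^i_t)$ is a bounded probability density. After convolving with $\psi_r$ and averaging over $i$, the regions $\{d\ge2\mathfrak x\}$ therefore contribute to \eqref{eq:split} at most
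\[
C\int_0^1h(\xi)\,\xi^2\dd\xi+C\sup_{\xi\ge1}h(\xi)\lesssim\lambda\mathfrak x+\mathfrak p.
\]
Here we used $\mathfrak x\ge r^2$, and $\mathfrak a(t-\xi/4)\le4\mathfrak p/\xi$, which holds because $\mathfrak a$ is non-decreasing.

On the ball $\{d<2\mathfrak x\}$, each of the two point fields has $L^1$-norm $O(\mathfrak x)$, by \eqref{eq:LW}. After convolution with $\psi_r$, this part is at most $C\mathfrak xr^{-3}\one_{|y-\bar X_t|\le3r}$. By \eqref{eq:LLN}, its average over $i$ is $O(\mathfrak x)$. Adding $|\mathsf R_t|\lesssim\nu$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Point i) is contained in Lemma~\ref{lem:wp}.

If $\err\le N^{-\eta}$ and $N$ is large, Point ii) follows from Theorem~\ref{thm:noisy}, because $e^{C\Lambda}N^{4\delta}\lesssim N^\eta$. In the remaining cases $N^\eta\err\gtrsim1$, while by \eqref{eq:apriori} the left side of \eqref{eq:main} is $O(1+\err)$.

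For Point iii), add and subtract $\frac1N\sum_i\phi(\bar Z^i_t)$. By exchangeability and the independence of the $\bar Z^i$,
\[
\EE|\langle\phi,\mu^N_t-f_t\rangle|^2\lesssim\|\phi\|^2_{W^{1,\infty}}\Big(\EE\big[1\wedge|Z^1_t-\bar Z^1_t|^2\big]+\frac1N\Big),
\]
and $1/N\le\err$.

For Point iv), we work on the event \eqref{eq:LLN}. Set $b:=r/(2(1+T)^2)$ and take $r_0\le1/2$. The function $\mathfrak a$ is continuous on $[0,T]$. At $t=0$ the sum in \eqref{eq:split} vanishes, so $\mathfrak a(0)\le C\nu<b$ for $r_0$ small. As long as $\mathfrak a(t)\le b$, Lemma~\ref{lem:Lip} applies. Since $F$ is bounded and Lipschitz, it gives
\[
\mathfrak a(t)\lesssim\lambda\,\mathfrak x(t)+\mathfrak p(t)+\nu.
\]
Hence $\mathsf z:=\mathfrak p+\sqrt\lambda\,\mathfrak x$ satisfies $\dot{\mathsf z}\le C\sqrt\lambda\,\mathsf z+C\nu$ and $\mathsf z(0)\le\sqrt\lambda\,\nu$. On this time interval we deduce
\[
\mathfrak a+\mathfrak p+\lambda\mathfrak x\lesssim e^{C\sqrt\lambda}\nu.
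\]
Now $\nu/r\le r+\sqrt\ell\,N^{-3\eta/2}$ and $\lambda\le\ell$. For $r_0$ small, the last bound therefore implies $\mathfrak a\le b/2$. By continuity it holds on all of $[0,T]$, and together with Lemma~\ref{lem:Lip} it proves Point iv).
\end{proof}

\begin{thebibliography}{GLM24}

\bibitem[BJS22]{BJS22} D.~Bresch, P.-E.~Jabin and J.~Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. arXiv:2203.15747.

\bibitem[Bre00]{Bre00} Y.~Brenier. Convergence of the Vlasov--Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25, 2000.

\bibitem[CG16]{CG16} R.~Catellier and M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126, 2016.

\bibitem[DJ26]{DJ26} M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

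\bibitem[DL89]{DL89} R.~J.~DiPerna and P.-L.~Lions. Global weak solutions of Vlasov--Maxwell systems. \emph{Comm. Pure Appl. Math.} 42, 1989.

\bibitem[EK20]{EK20} Y.~Elskens and M.~K.-H.~Kiessling. Microscopic foundations of kinetic plasma theory: the relativistic Vlasov--Maxwell equations and their radiation-reaction-corrected generalization. \emph{J. Stat. Phys.} 180, 2020.

\bibitem[EKR09]{EKR09} Y.~Elskens, M.~K.-H.~Kiessling and V.~Ricci. The Vlasov limit for a system of particles which interact with a wave field. \emph{Comm. Math. Phys.} 285, 2009.

\bibitem[FLP06]{FLP06} D.~Feyel and A.~de La Pradelle. Curvilinear integrals along enriched paths. \emph{Electron. J. Probab.} 11, 2006.

\bibitem[FP25]{FP25} M.~Feistl-Held and P.~Pickl. On the mean-field limit for the Vlasov--Poisson system. arXiv preprint, 2025.

\bibitem[FW26]{FW26} X.~Feng and Z.~Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

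\bibitem[GLM24]{GLM24} L.~Galeati, K.~L\^e and A.~Mayorcas. Quantitative propagation of chaos for singular interacting particle systems driven by fractional Brownian motion. arXiv preprint, 2024.

\bibitem[Gol12]{Gol12} F.~Golse. The mean-field limit for a regularized Vlasov--Maxwell dynamics. \emph{Comm. Math. Phys.} 310, 2012.

\bibitem[GS86]{GS86} R.~T.~Glassey and W.~A.~Strauss. Singularity formation in a collisionless plasma could occur only at high velocities. \emph{Arch. Ration. Mech. Anal.} 92, 1986.

\bibitem[Gub04]{Gub04} M.~Gubinelli. Controlling rough paths. \emph{J. Funct. Anal.} 216, 2004.

\bibitem[HJ07]{HJ07} M.~Hauray and P.-E.~Jabin. $N$-particles approximation of the Vlasov equations with singular potential. \emph{Arch. Ration. Mech. Anal.} 183, 2007.

\bibitem[JTT18]{JTT18} J.-F.~Jabir, D.~Talay and M.~Toma\v{s}evi\'c. Mean-field limit of a particle approximation of the one-dimensional parabolic--parabolic Keller--Segel model without smoothing. \emph{Electron. Commun. Probab.} 23, 2018.

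\bibitem[JW26]{JW26} N.~Jiang and J.~Wu. Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems. arXiv:2609.23709.

\bibitem[KS00]{KS00} A.~Komech and H.~Spohn. Long-time asymptotics for the coupled Maxwell--Lorentz equations. \emph{Comm. Partial Differential Equations} 25, 2000.

\bibitem[Laz16]{Laz16} D.~Lazarovici. A particle approximation for the relativistic Vlasov--Maxwell dynamics. arXiv:1602.07251.

\bibitem[LP17]{LP17} D.~Lazarovici and P.~Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 225, 2017.

\bibitem[NN26]{NN26} P.~T.~Nam and T.~T.~Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

\bibitem[Ser20]{Ser20} S.~Serfaty. Mean field limit for Coulomb-type flows (with an appendix by M.~Duerinckx and S.~Serfaty). \emph{Duke Math. J.} 169, 2020.

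\bibitem[Spo04]{Spo04} H.~Spohn. \emph{Dynamics of Charged Particles and Their Radiation Field}. Cambridge University Press, 2004.

\bibitem[Szn91]{Szn91} A.-S.~Sznitman. Topics in propagation of chaos. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, Lecture Notes in Math. 1464, Springer, 1991.

\bibitem[Tom23]{Tom23} M.~Toma\v{s}evi\'c. Propagation of chaos for stochastic particle systems with singular mean-field interaction of $L^q$--$L^p$ type. arXiv:2307.09024.

\bibitem[Wol84]{Wol84} S.~Wollman. An existence and uniqueness theorem for the Vlasov--Maxwell system. \emph{Comm. Pure Appl. Math.} 37, 1984.

\end{thebibliography}

\end{document}
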